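\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypo}{Hypothesis}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent{\bf\boldmath #1}}

\title{Optimal rate for the hydrodynamic limit of the\\ Asymmetric Simple Exclusion Process with shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We quantify the convergence of the asymmetric simple exclusion process on $\Z$ to the entropy solution of the Burgers equation. The initial profile is an arbitrary measurable function, so the solution may have infinitely many shocks. We prove that, on a macroscopic window and at a time of order $N$, the process can be coupled with the local equilibrium product measure so that the two differ on a fraction $O(N^{-1/3})$ of the sites. For deterministic initial data, this order is exact whenever the solution does not take only the values $0$ and $1$. For Bernoulli initial data, it is exact whenever the derivative of the solution does not vanish almost everywhere. The exponent $1/3$ is optimal even for the mean density, over profiles of bounded variation.
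\end{abstract}

\section{Introduction}

Let $p>q\ge0$ with $p-q=1$. Attach to each bond $(z,z+1)$ of $\Z$ two Poisson clocks of rates $p$ and $q$, all independent. When the first (resp.\ second) clock rings, a particle at $z$ (resp.\ $z+1$) crosses the bond if the other end is empty. This defines the asymmetric simple exclusion process (ASEP in short) $\eta_t\in\{0,1\}^\Z$, whose law at time $t$ is denoted by $\mu_t$. On large scales its density follows the entropy solution of
\begin{equation}\label{burgers}
\partial_tu+\partial_x\chi(u)=0,\qquad u(0,\cdot)=u_0,\qquad \chi(\rho)=\rho(1-\rho).
\end{equation}
The associated local equilibrium is the product measure $\nu_t$ on $\{0,1\}^\Z$ with means $\bar u_t(x)=\int_{x-1}^xu(t,z)\,dz$.

We want to know how far $\mu_t$ is from $\nu_t$. On a finite interval $\Lambda\subset\Z$ we use the Wasserstein distance
\[
\W_\Lambda(\mu,\nu)=\inf\E|\eta-\zeta|_\Lambda,\qquad |\eta-\zeta|_\Lambda=\sum_{x\in\Lambda}|\eta(x)-\zeta(x)|,
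\]
where the infimum is over the couplings $(\eta,\zeta)$ of $\mu$ and $\nu$. The hydrodynamic regime corresponds to $u_0=\rho_0(\cdot/N)$, with $t$ and $|\Lambda|$ of order $N$.

Convergence without a rate is classical. The hydrodynamic limit for general profiles is due to \citet{Rez91}, and local equilibrium to \citet{Lan93} and \citet{BM06}. The methods that give rates are of two kinds. The first kind compares $\mu_t$ with $\nu_t$ on the whole system, following \citet{Yau91}. Thus \citet{JM18} treat weakly asymmetric exclusion, and \citet{MMM24} obtain a rate in the distance $\W$ for symmetric zero-range processes. As the latter authors stress, these methods need a regular limit, and the case of shocks is left open. The second kind comes from the Kardar--Parisi--Zhang theory. It gives the order $t^{1/3}$ of the current fluctuations in equilibrium (\citet{BS10}, \citet{LS23}), concentration bounds for some profiles without shocks (\citet{ACG23}), and scaling limits near one characteristic (\citet{ACH24}). For last passage percolation, it also gives stationarity on one window of size $o(t^{2/3})$ (\citet{BBS21}). These results do not bound the distance between the laws on a macroscopic window. We show that
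\begin{itemize}
\item for every measurable profile, before and after shocks,
$\W_\Lambda(\mu_t,\nu_t)\le Ct^{-1/3}(|\Lambda|+t)$;
\item in the hydrodynamic regime, a matching lower bound holds for each fixed profile, apart from explicit degenerate cases;
\item the $L^1$ error on the mean density is $O(N^{-1/3})$, and this is optimal over profiles of bounded variation.
\end{itemize}
The last point separates ASEP from monotone difference schemes for \eqref{burgers}, which converge at the rate $N^{-1/2}$ on that class (\citet{Kuz76}).

A shock dissipates a macroscopic amount of entropy, and we use no entropy estimate. We build the coupling directly. On each block of length $t^{2/3}$, the process is compared with an equilibrium process driven by the same clocks. These equilibrium processes are then made independent, by keeping for each of them only the clocks in a thin triangle along a backward characteristic. The triangles are disjoint because backward characteristics do not cross, whatever the shocks.

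Section \ref{s:main} contains the assumptions and the four theorems. In Section \ref{s:one} we expand the error on the height function. Section \ref{s:two} constructs the coupling, and Section \ref{s:three} gives the lower bounds. All the fluctuation estimates are proved here, since we need them uniformly up to the densities $0$ and $1$.

\medskip\noindent{\bf Notation.}
\begin{itemize}
\item {\bf Scales.} For $t\ge1$ we set $\ell=t^{2/3}$ and $\delta=t^{-1/3}$. Thus $\delta t=\ell$ and $\delta\ell=1/\delta=t^{1/3}$. The characteristic speed is $v(\rho)=1-2\rho$, and $\tau=q/p$.
\item {\bf Constants.} $c$, $C$ and $C_m$ are positive constants which may change from line to line. Unless otherwise stated, they depend only on $p$, on the index $m$, and on the constants of Hypothesis \ref{h1}.
\item {\bf\boldmath$O(a)$.} For a random variable $X$ and a number $a>0$, $X=O(a)$ means $\|X\|_{L^m}\le C_ma$ for all $m\ge1$. The inequality $X\le X'+O(a)$ means $(X-X')^+=O(a)$.
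\end{itemize}

\section{Main results}\label{s:main}

\subsection{Hypotheses}
The profile $u_0:\R\to[0,1]$ is measurable. The configuration $\eta_0$ is independent of the clocks. For integers $a<b$, put $S_{a,b}=\sum_{a<x\le b}(\eta_0(x)-\bar u_0(x))$.

\begin{hypo}\label{h1}
For each $m\ge1$ there is $A_m$ such that $\|S_{a,b}\|_{L^m}\le A_m\sqrt{b-a}$ for all $a<b$.
\end{hypo}
\begin{hypo}\label{h2}
$\eta_0$ is deterministic and $|S_{a,b}|\le1$ for all $a<b$.
\end{hypo}
\begin{hypo}\label{h3}
$\eta_0$ has law $\nu_0$.
\end{hypo}
Hypotheses \ref{h2} and \ref{h3} each imply Hypothesis \ref{h1}, with universal constants. Every profile admits a configuration satisfying Hypothesis \ref{h2}, by rounding its primitive. Conversely, every configuration satisfies it with $u_0(z)=\eta_0(\lceil z\rceil)$.

\subsection{Height functions and the Hopf--Lax formula}
A height function is a map $h:\Z\to\Z$ such that $\eta[h](x):=h(x-1)-h(x)\in\{0,1\}$. Let $h_0$ be the height function of $\eta_0$ with $h_0(0)=0$. Let $h_t(x)-h_0(x)$ be the net number of jumps from $x$ to $x+1$ up to time $t$. Then $\eta[h_t]=\eta_t$.

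On the macroscopic side, fix $t$ and set
\[
H_0(z)=-\int_0^zu_0,\quad Q(z)=\frac{(t-z)^2}{4t},\quad F_x(z)=H_0(z)+Q(x-z),\quad H_t(x)=\min_{z\in\R}F_x(z).
\]
Let $y(x)$ be the smallest minimizer of $F_x$. It lies in $[x-t,x+t]$ and is nondecreasing in $x$. By the Lax--Oleinik formula (\citet[Section 3.4]{Eva10}), $u(t,\cdot)=-H_t'$ a.e., and we may take
\begin{equation}\label{lax}
u(t,x)=\frac{t-x+y(x)}{2t},\qquad\text{that is,}\qquad y(x)=x-v(u(t,x))\,t.
\end{equation}
We will use two elementary consequences. Since $F_x-F_{x+r}$ is affine with slope $r/(2t)$,
\begin{equation}\label{growth}
F_x(z)-F_x(y(x+r))\ge\frac{r}{2t}\,\big(z-y(x+r)\big)\qquad(z,r\in\R).
\end{equation}
Next, let points $x_j$ be spaced $n$ apart in an interval of length $L$, and let $r\ge n$. The intervals $[x_j-r,x_j+r]$ cover each point at most $3r/n$ times, so
\begin{equation}\label{sum}
\sum_j\big(y(x_j+r)-y(x_j-r)\big)\le\frac{3r}{n}\,(L+2r+2t).
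\end{equation}
Finally, the initial error is $B(z)=(h_0-H_0)(\lfloor z\rfloor)$, for $z\in\R$.

\subsection{Main results}
The first result says that, to leading order, the error on the height is the initial error carried along the characteristic.

\begin{thm}\label{t1}
Assume Hypothesis \ref{h1}. For $t\ge1$ and $x\in\Z$,
\[
h_t(x)-H_t(x)=B(y(x))+R(x),\qquad R(x)=O\Big(t^{1/3}+\delta\big(y(x+\ell)-y(x-\ell)\big)\Big).
\]
In particular, by \eqref{sum}, $\sum_{x\in\Lambda}\E|R(x)|\le Ct^{1/3}(|\Lambda|+t)$ for every finite interval $\Lambda$.
\end{thm}

The leading term was identified by \citet{FF94} in equilibrium, and by \citet{Rez02} and \citet{Sep02} for totally asymmetric dynamics. We need the remainder without any logarithmic loss. Our main result is the following.

\begin{thm}\label{t2}
Assume Hypothesis \ref{h1}. For $t\ge1$ and every finite interval $\Lambda$,
\[
\W_\Lambda(\mu_t,\nu_t)\le C\,t^{-1/3}\,(|\Lambda|+t).
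\]
\end{thm}

The constant does not involve any regularity of $u_0$. The theorem bounds the error on sums of translates of any local function, and in particular
\begin{equation}\label{mean}
\sum_{x\in\Lambda}|\E\eta_t(x)-\bar u_t(x)|\le C\,t^{-1/3}(|\Lambda|+t).
\end{equation}
In the hydrodynamic regime, the error per site is thus $O(N^{-1/3})$. This order is attained.

\begin{thm}\label{t3}
Fix a measurable $\rho_0:\R\to[0,1]$, $T>0$ and $a<b$. Let $\varrho$ be the entropy solution at time $T$ started from $\rho_0$; by \eqref{lax}, it is differentiable a.e. Take $u_0=\rho_0(\cdot/N)$, $t=NT$ and $\Lambda=(Na,Nb]\cap\Z$. Assume one of the following:
\begin{itemize}
\item[(i)] Hypothesis \ref{h2} holds, and $0<\varrho<1$ on a subset of $(a,b)$ of positive measure;
\item[(ii)] Hypothesis \ref{h3} holds, and $\varrho'\ne0$ on a subset of $(a,b)$ of positive measure.
\end{itemize}
Then $\liminf_{N\to\infty}N^{-2/3}\,\W_\Lambda(\mu_t,\nu_t)>0$.
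\end{thm}

Some condition is needed in (ii), since $\mu_t=\nu_t$ when $\rho_0$ is constant. The weaker bound \eqref{mean} is also optimal in the worst case.

\begin{thm}\label{t4}
For every large enough $t$, there is a profile $u_0$ of total variation at most $1$ such that, under Hypothesis \ref{h3},
$\sum_{|x|\le t}|\E\eta_t(x)-\bar u_t(x)|\ge c\,t^{2/3}$.
\end{thm}

The proofs rely on nearest-neighbour jumps in dimension one. We make no claim for other exclusion processes.

\section{Proof of Theorem \ref{t1}}\label{s:one}

{\bf Conventions for all the proofs.} We write $\Phi_th$, or simply $\Phi h$, for the height at time $t$ started from $h$. Unless otherwise stated, all processes use the same clocks, and the family of their initial data is independent of the clocks. Almost surely, the bonds without a ring in $[0,t]$ cut $\Z$ into finite pieces, which evolve separately.

A ring of rate $p$ on $(x,x+1)$ replaces $h(x)$ by $h(x-1)\wedge(h(x+1)+1)$. A ring of rate $q$ replaces it by $(h(x-1)-1)\vee h(x+1)$. Hence $\Phi$ preserves the order of heights and commutes with adding constants. It also preserves the order of configurations, and the Bernoulli measures of constant density are invariant (\citet[Chapter VIII]{Lig85}). The map $h\mapsto(x\mapsto h(-x)-x)$ exchanges left and right as well as particles and holes. It preserves the order of heights and the law of the dynamics. We call it the \emph{symmetry}.

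Let $V(x)=\max(-x,0)$. For an interval $J$ with integer or infinite endpoints, set
\[
h^J=\min_{z\in J\cap\Z}\big(h(z)+V(\cdot-z)\big).
\]
This is the largest height function equal to $h$ on $J$. Its configuration is full to the left of $J$ and empty to the right. We write $h^{\le y}$ and $h^{\ge y}$ for half-lines, so that $h=h^{\le y}\wedge h^{\ge y}$. The function $\Phi h^{\ge y}-\Phi h$ is nonnegative and nonincreasing. So if it vanishes at $x$, it vanishes on $[x,\infty)$.

Let $(U_z)$ be i.i.d.\ uniform variables on $(0,1)$. Let $g^{\lambda,\rho}$ be the height function vanishing at $0$ with configuration $\1_{U_z<\lambda}$ for $z\le0$ and $\1_{U_z<\rho}$ for $z\ge1$. It is nondecreasing in $\lambda$ and nonincreasing in $\rho$. We put $g^\rho=g^{\rho,\rho}$ and $\xi^\rho_t=\eta[\Phi_tg^\rho]$.

\subsection{Preliminary estimates}
The first lemma says that $\Phi$ almost commutes with the minimum $h^{\le y}\wedge h^{\ge y}$. Controlling the labels of second class particles by a reversible measure is an idea of \citet{BS10}.

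\begin{lem}\label{l:env}
Let $h$ be a height function and $y\in\Z$. Put $f=\Phi h$, $f^-=\Phi h^{\le y}$ and $f^+=\Phi h^{\ge y}$. There is a random integer $\Gamma\ge0$, with $\P(\Gamma>k)\le Ce^{-ck}$, such that for all $x$:
\begin{itemize}
\item[(i)] $f(x)\ge f^-(x)\wedge f^+(x)-\Gamma$;
\item[(ii)] if $f^-(x)-f(x)>2\Gamma$, then $f^+(x)=f(x)$;
\item[(iii)] if $f^-(x)\le f^+(x)$, then $\eta[f]$ and $\eta[f^-]$ differ at no more than $\Gamma$ sites of $(-\infty,x]$; if $f^-(x)\ge f^+(x)$, the same holds for $\eta[f]$ and $\eta[f^+]$ on $(x,\infty)$.
\end{itemize}
\end{lem}

\begin{proof}
At all times $\eta[f^-]\le\eta[f]\le\eta[f^+]$. The function $D=f^--f^+$ increases by one at the sites where $\eta[f^-]<\eta[f^+]$, and is constant elsewhere. Give such a site $x$ the label $D(x)$. The labels form a fixed interval of $\Z$. Let $\sigma_i$ be the value of $\eta[f]$ at the site labelled $i$. Initially $\sigma_i=\1_{i\ge1}$. The identities
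\begin{equation}\label{labels}
f^-(x)-f(x)=\sum_{i\le D(x)}\sigma_i,\qquad f^+(x)-f(x)=\sum_{i>D(x)}(1-\sigma_i)
\end{equation}
hold at time $0$, and persist by conservation of particles. Let $\Gamma\ge0$ be the least integer such that, at time $t$, $\sigma_i=0$ for $i\le-\Gamma$ and $\sigma_i=1$ for $i>\Gamma$. Then (iii) holds by definition, and (i) and (ii) follow from \eqref{labels}.

The sequence $\sigma$ changes only at rings on a bond joining two labelled sites. Such rings do not affect $(f^-,f^+)$. So, given the trajectory of $(f^-,f^+)$, $\sigma$ is an exclusion process with rates $p,q$ whose bonds are switched on and off at prescribed times. If $q=0$, it does not move and $\Gamma=0$. If $q>0$, the product measure $\pi$ with $\pi(\sigma_i=1)=1/(1+\tau^{i-1/2})$ is reversible for each bond, hence invariant. It gives the initial state a mass at least $\prod_{i\ge1}(1+\tau^{i-1/2})^{-2}>0$. Thus the conditional law of $\sigma$ at time $t$ is at most $C\pi$, and $\P(\Gamma>k)\le C\tau^k$.
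\end{proof}

The next lemma rests on an exponential identity of the type found by \citet{Rai00} and \citet{EJS20}. \citet{LS23} use its six-vertex version to study ASEP. We give a direct proof. Set
\begin{equation}\label{psi}
\psi(w)=t\chi(w)-xw=Q(x)-t(w-w_0)^2,\qquad w_0=\frac{t-x}{2t}.
\end{equation}

\begin{lem}\label{l:exp}
Let $\lambda\ne\rho$ in $(0,1)$, $x\in\Z$ and $k\ge0$. Let $\bar\psi$ be the average of $\psi$ between $\lambda$ and $\rho$ for the measure $dw/\chi(w)$. If $\lambda<\rho$, then
$\P(\Phi g^{\lambda,\rho}(x)\ge\bar\psi+k)\le e^{-4|\rho-\lambda|k}$. If $\lambda>\rho$, the same bound holds for $\P(\Phi g^{\lambda,\rho}(x)\le\bar\psi-k)$.
\end{lem}

\begin{proof}
Let $\varepsilon=\int_\lambda^\rho dw/\chi(w)=\log\frac{\rho(1-\lambda)}{\lambda(1-\rho)}$, so that $|\varepsilon|\ge4|\rho-\lambda|$. By Markov's inequality, it suffices to prove
\begin{equation}\label{ejs}
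\E e^{\varepsilon\Phi g^{\lambda,\rho}(x)}=e^{t(\rho-\lambda)}\Big(\frac{1-\rho}{1-\lambda}\Big)^x=e^{\varepsilon\bar\psi}.
\end{equation}
The weight $e^{\varepsilon g^{\lambda,\rho}(x)}$ has mean $((1-\rho)/(1-\lambda))^x$, and tilting by it moves the jump of the initial density from $0$ to $x$. So we may take $x=0$.

Let $\nu$ be the initial law and $\mathcal J_t$ the current through $(0,1)$. The generator $\mathcal L_\varepsilon$ of the semigroup $\varphi\mapsto\E_\eta[e^{\varepsilon\mathcal J_t}\varphi(\eta_t)]$ is that of ASEP, with the gain terms of the bond $(0,1)$ multiplied by $e^{\pm\varepsilon}$. This is a bounded perturbation, so local functions form a core. For a local $\varphi$, the bond $(z,z+1)$ contributes $\int\varphi\,(\eta(z+1)-\eta(z))\,d\nu$ to $\int\mathcal L_\varepsilon\varphi\,d\nu$. For $z\ne0$ this follows by exchanging the two sites. For $z=0$ it follows in the same way, because $e^\varepsilon$ is the ratio of the probabilities of the patterns $01$ and $10$. The sum over $z$ telescopes to $(\rho-\lambda)\int\varphi\,d\nu$. So $\nu$ is an eigenmeasure of the semigroup, which gives \eqref{ejs}.
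\end{proof}

We deduce that an equilibrium process only feels its initial data near the characteristic. This is the analogue of the exit point bounds of \citet{EJS20}.

\begin{lem}\label{l:loc}
Let $t\ge1$, $r\ge0$ and $x,y\in\Z$.
\begin{itemize}
\item[(i)] For any $h$ and $x\ge y+t+r$, we have $\P(\Phi h^{\ge y}(x)\ne\Phi h(x))\le Ce^{-cr/\ell}$.
\item[(ii)] Let $\rho\in[0,1]$ and $g=g^\rho$. If $J$ contains $[x-v(\rho)t-r,\,x-v(\rho)t+r]$, then $\P(\Phi g^J(x)\ne\Phi g(x))\le Ce^{-cr/\ell}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We may take $y=0$ and $h(0)=0$. Let $S$ be the position at time $t$ of a random walk from $0$ with rates $p$ to the right and $q$ to the left. Then $\P(S>x)\le Ce^{-r/\sqrt t}$. If $q=0$, the rightmost discrepancy between the two configurations is dominated by $S$, and we are done.

If $q>0$, we use the transform of \citet{Gar88}. For $Z=\tau^h$, the generator applied to $Z(x)$ gives
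\[
Z(x)\big(\eta(x+1)-\eta(x)\big)=p\big(Z(x-1)-Z(x)\big)+q\big(Z(x+1)-Z(x)\big).
\]
All terms grow at most exponentially in $x$, so $\E\tau^{\Phi h(x)}=\E\tau^{h(x-S)}$. Therefore
\[
\E\big[\tau^{\Phi h(x)}-\tau^{\Phi h^{\ge0}(x)}\big]\le\P(S>x),\qquad \E\big[1-\tau^{\Phi V(x)}\big]\le\P(S>x).
\]
Both brackets are nonnegative, and $h^{\ge0}\le V$. If $\Phi h(x)<\Phi h^{\ge0}(x)$, one of the brackets is at least $1-\tau$: the second one if $\Phi V(x)\ge1$, the first one otherwise. This proves (i).

(ii) By translation, it is enough to prove the following claim. If $x\ge v(\rho)t+r$, and $h$ is either $g$ or $g^{\le y'}$ with $y'\ge0$, then
\begin{equation}\label{claim}
\P\big(\Phi h(x)=\Phi g(x),\ \Phi h^{\ge0}(x)\ne\Phi h(x)\big)\le Ce^{-cr/\ell}.
\end{equation}
Indeed, $h=g$ gives (ii) for right half-lines, the symmetry gives it for left half-lines, and then $h=g^{\le y'}$ gives it for bounded intervals.

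We may assume $r\ge12\ell$. If $\rho=1$, then $h^{\ge0}=h$. If $\rho\le3\delta$, then $x\ge t+r/2$ and (i) applies. In the remaining case, set $\lambda=\rho-\delta$ and $k=\delta r/50$. On $[\lambda-\delta,\rho]$ we have $\psi'\le4\ell-r\le-r/2$. So the average of $\psi$ on $[\lambda-\delta,\lambda]$ is at least $\psi(\lambda)$. Since $\chi(w+\delta/2)\le\frac32\chi(w)$ for $w\ge\delta$, the upper half of $[\lambda,\rho]$ carries at least $2/5$ of its mass for $dw/\chi(w)$. So the average of $\psi$ on $[\lambda,\rho]$ is at most $\psi(\lambda)-5k$.

By Lemmas \ref{l:exp} and \ref{l:env}(i), outside an event of probability $Ce^{-cr/\ell}$,
\begin{align*}
\Phi g^{\lambda,0}(x)&\ge\Phi g^{\lambda,\lambda-\delta}(x)>\psi(\lambda)-k,\\
\Phi g^{\lambda,0}(x)\wedge\Phi g^{1,\rho}(x)&\le\Phi g^{\lambda,\rho}(x)+k<\psi(\lambda)-3k.
\end{align*}
Hence $\Phi g(x)\le\Phi g^{1,\rho}(x)<\psi(\lambda)-3k$. Also $h^{\le0}=g^{\rho,0}\ge g^{\lambda,0}$. Thus $\Phi h^{\le0}(x)-\Phi g(x)>2k$, and Lemma \ref{l:env}(ii) applied to $h$ gives \eqref{claim}.
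\end{proof}

\subsection{Comparison with equilibrium on one block}
Say that $h$ \emph{exits left of $y$ at $x$} if $\Phi h^{\le y}(x)\le\Phi h^{\ge y}(x)$, and \emph{right of $y$ at $x$} if $\Phi h^{\le y}(x)\ge\Phi h^{\ge y}(x)$. Exiting left of $y$ implies exiting left of any larger integer, and similarly on the right. The next lemma is a version for ASEP of the comparison argument of \citet{CP15}.

\begin{lem}\label{l:comp}
Let $t\ge1$, $\rho\in[0,1]$, $I=(x,x+n]\cap\Z$ with $x\in\Z$ and $n\le\ell$, and $y_0=x-v(\rho)t$. Let $d_K\ge K\ell$, $K=1,2,\dots$, be numbers. Suppose that, for all $m$ and $K$, with probability at least $1-C_mK^{-m}$, the height $h$ exits left of $\lceil y_0+d_K\rceil$ at $x+n$ and right of $\lfloor y_0-d_K\rfloor$ at $x$. Then, whatever the joint law of $h$ and $(U_z)$,
\[
\big|\eta[\Phi h]-\xi_t^\rho\big|_I=O\Big(\delta\sum_{K\ge1}K^{-4}d_K\Big).
\]
\end{lem}

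\begin{proof}
Fix $K$. Let $y=\lceil y_0+d_K\rceil$, $\alpha=(\rho+d_K/t)\wedge1$ and $\beta=(\rho-d_K/t)\vee0$. The configuration of $h^{\le y}$ is empty on $(y,\infty)$, and that of $(g^\alpha)^{\ge y}$ is full on $(-\infty,y]$. So they are ordered, and
\[
\eta[\Phi h^{\le y}]\le\eta[\Phi(g^\alpha)^{\ge y}].
\]
If $\alpha<1$, then $x-v(\alpha)t=y_0+2d_K\ge y+K\ell-1$. By Lemma \ref{l:loc}(ii), the right side equals $\xi^\alpha_t$ on $I$ with probability at least $1-Ce^{-cK}$. On the exit event, Lemma \ref{l:env}(iii) then gives $\eta[\Phi h]\le\xi_t^\alpha$ on $I$, except at $\Gamma$ sites at most. If $\alpha=1$, this inequality is trivial. In the same way $\eta[\Phi h]\ge\xi^\beta_t$ on $I$, except at $\Gamma'$ sites at most.

Moreover $\xi_t^\beta\le\xi_t^\rho\le\xi_t^\alpha$. So, on an event $E_K$ with $\P(E_K^c)\le C_mK^{-m}$, the distance to be estimated is at most
\[
Z_K=\sum_{z\in I}\big(\xi_t^\alpha(z)-\xi_t^\beta(z)\big)+\Gamma+\Gamma'.
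\]
The sum is a difference of two binomial variables, so $Z_K=O(nd_K/t+\sqrt n)=O(\delta d_K)$. Using the first $K$ for which $E_K$ occurs, the distance is at most $Z_1+\sum_{K\ge2}Z_K\1_{E_{K-1}^c}$. The Minkowski and Cauchy--Schwarz inequalities conclude.
\end{proof}

If $\eta[h]$ is Bernoulli of density $\rho$, Lemma \ref{l:loc}(ii) shows that $d_K=K\ell$ is admissible. So two such processes $\xi,\zeta$ with the same clocks satisfy, for any joint initial law,
\begin{equation}\label{force}
|\xi_t-\zeta_t|_I=O(t^{1/3})\qquad\text{for every interval $I$ with }|I|\le t^{2/3}.
\end{equation}

\subsection{An approximate Hopf--Lax formula}

\begin{lem}\label{l:wedge}
Let $t\ge1$ and $x\in\Z$.
\begin{itemize}
\item[(i)] If $|x|\le t+1$, then $\Phi V(x)\le Q(x)+O(t^{1/3})$.
\item[(ii)] If $J\subset[x-t-1,x+t+1]$ has length at most $\ell$, then for any $h$,
\[
\Phi h^J(x)\ge\min_{z\in J\cap\Z}\big(h(z)+Q(x-z)\big)-O(t^{1/3}).
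\]
\end{itemize}
\end{lem}

\begin{proof}
We first prove (ii). Translate so that $J=[0,n]$. Choose $\lambda>\rho$ in $(0,1)$, within $2\delta$ of $w_0$, with $\lambda-\rho=\delta/2$. Let $g=g^{\lambda,\rho}$. Then $h^J\ge g+\min_J(h-g)$. By Lemma \ref{l:exp} and \eqref{psi}, $\Phi g(x)\ge Q(x)-O(t^{1/3})$. It remains to note that $\max_J|g(z)+w_0z|=O(t^{1/3})$ and $Q(x-z)=Q(x)+w_0z+z^2/(4t)$. The proof of (i) takes two steps.

\step{Step 1: nearly linear data.} Let $\rho\in[0,1]$ and $|x-v(\rho)t|\le1$. Suppose that, uniformly in $K\ge1$,
\begin{equation}\label{regular}
\max_{|z|\le K\ell}|h(z)+\rho z|=O(K^2t^{1/3}).
\end{equation}
We show that $\Phi h(x)\le t\rho^2+O(t^{1/3})$.

Choose $\lambda<\lambda'$ in $(0,1)$, within $\delta$ of $\rho$, with $\lambda'-\lambda=\delta/2$. Let $\alpha\in\{\lambda,\lambda'\}$ and $J_K=[-\lfloor K\ell\rfloor,\lfloor K\ell\rfloor]$. Let $\kappa$ be the first $K$ such that $\Phi(g^\alpha)^{J_K}(x)=\Phi g^\alpha(x)$. By Lemma \ref{l:loc}(ii), $\P(\kappa>K)\le Ce^{-cK}$. We have $h\le(g^\alpha)^{J_K}+M_K$, where $M_K=\max_{J_K}|h-g^\alpha|=O(K^2t^{1/3})$. By the Cauchy--Schwarz inequality, $M_\kappa=O(t^{1/3})$. So $\Phi h(x)\le\Phi g^\alpha(x)+O(t^{1/3})$ for both values of $\alpha$. Finally, by Lemmas \ref{l:env}(i) and \ref{l:exp},
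\[
\Phi g^\lambda(x)\wedge\Phi g^{\lambda'}(x)\le\Phi g^{\lambda,0}(x)\wedge\Phi g^{1,\lambda'}(x)\le\Phi g^{\lambda,\lambda'}(x)+\Gamma\le Q(x)+O(t^{1/3}),
\]
and $Q(x)=t\rho^2+O(1)$.

\step{Step 2: doubling the time.} Fix $\rho\in[0,1]$ and put $x_s=\lfloor v(\rho)s\rfloor$. We claim that $h=\Phi_tV(x_t+\cdot)-\Phi_tV(x_t)$ satisfies \eqref{regular}. Since $V^{\le0}=V^{\ge0}=V$, the height $V$ exits both left and right of $0$, at every site. Cover $[x_t-K\ell,x_t+K\ell]$ by at most $CK$ blocks of length $\lfloor\ell\rfloor$. For each of them $|y_0|\le(K+2)\ell$, so Lemma \ref{l:comp} applies with $d_{K'}=(K'+K+2)\ell$. It bounds the distance to $\xi_t^\rho$ on the block by $O(Kt^{1/3})$. The maximum of the centred partial sums of $\xi^\rho_t$ on the interval is $O(\sqrt{K\ell})$. This proves the claim.

By the Markov property and Step 1, for every $s\ge1$,
\[
\Phi_{2s}V(x_{2s})-\Phi_sV(x_s)\le s\rho^2+O(s^{1/3}).
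\]
Sum this over $s=t/2,t/4,\dots$, down to a time in $[1,2)$, where $\Phi_sV(x_s)=O(1)$. We get $\Phi_tV(x_t)\le t\rho^2+O(t^{1/3})$. Choosing $\rho$ with $|x-x_t|\le2$ gives (i).
\end{proof}

\begin{prop}\label{p:hl}
Assume Hypothesis \ref{h1}. Let $t\ge1$, $x\in\Z$, $y_*\in[x-t,x+t]$, $z_-=\lfloor x-t\rfloor$ and $z_+=\lceil x+t\rceil$. For every integer $z_0\ge y_*$,
\begin{equation}\label{upper}
h_t(x)\le\Phi h_0^{\le z_0}(x)\le F_x(y_*)+B(y_*)+O(t^{1/3}).
\end{equation}
For every integer $z_0\in[z_-,z_+]$, there is a nonnegative $\Theta=O(t^{1/3})$ such that
\begin{equation}\label{lower}
\Phi h_0^{\ge z_0}(x)\ge B(y_*)+\min_{z_0\le z\le z_+}\Big\{F_x(z)-\Theta\big(1+|z-y_*|/\ell\big)^{2/3}\Big\}.
\end{equation}
For $z_0=z_-$, the left side of \eqref{lower} may be replaced by $h_t(x)$.
\end{prop}

\begin{proof}
We have $h_0^{\le z_0}\le h_0(\lfloor y_*\rfloor)+V(\cdot-\lfloor y_*\rfloor)$, so \eqref{upper} follows from Lemma \ref{l:wedge}(i).

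For \eqref{lower}, cut $[z_0,z_+]$ into closed intervals $J_1,\dots,J_M$ of length $\lfloor\ell\rfloor$, the last one possibly shorter. Here $M\le Ct^{1/3}$. Apply Lemma \ref{l:env}(i) at the successive endpoints. The errors add up to $O(M)$, so
\[
\Phi h_0^{\ge z_0}(x)\ge\min_i\Phi h_0^{J_i}(x)\wedge\Phi h_0^{\ge z_+}(x)-O(t^{1/3}).
\]
For $h_t(x)$, one more application adds the term $\Phi h_0^{\le z_-}(x)$ to the minimum. The full and the empty configurations do not move. Comparing with them,
\begin{align*}
\Phi h_0^{\ge z_+}(x)&\ge h_0(z_+)+z_+-x\ge h_0(z_+)+Q(x-z_+)-1,\\
\Phi h_0^{\le z_-}(x)&\ge h_0(z_-)\ge h_0(z_-)+Q(x-z_-)-1.
\end{align*}
The other terms are bounded by Lemma \ref{l:wedge}(ii). Recall that $h_0(z)+Q(x-z)=F_x(z)+B(z)$.

By dyadic chaining, the oscillation of $B$ on an interval of length $2^j$ has $L^m$ norm at most $C\sum_{k\le j}2^{(j-k)/m}A_m2^{k/2}\le C_m2^{j/2}$, for $m\ge3$. So, with $a_i=1+\operatorname{dist}(y_*,J_i)/\ell$, we have $\max_{J_i}|B-B(y_*)|=O(t^{1/3}a_i^{1/2})$. We obtain the lower bound
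\[
B(y_*)+\min_i\big(\min_{J_i}F_x-E_i\big),\qquad 0\le E_i=O(t^{1/3}a_i^{1/2}).
\]
Take $\Theta=\max_iE_ia_i^{-2/3}$. For $m\ge7$, $\E\Theta^m\le C_mt^{m/3}\sum_ia_i^{-m/6}\le C_mt^{m/3}$.
\end{proof}

\subsection{Expansion of $h_t(x)-H_t(x)$}
Apply Proposition \ref{p:hl} with $y_*=y(x)$. The bound \eqref{upper} gives $R(x)\le O(t^{1/3})$. Let $w=(y(x+\ell)-y(x-\ell))/\ell$. By \eqref{growth} with $r=\pm\ell$,
\[
F_x(z)-H_t(x)\ge\tfrac12t^{1/3}\big(|z-y_*|/\ell-w\big).
\]
Hence \eqref{lower} gives
\[
R(x)\ge\min_{a\ge1}\big\{\tfrac12t^{1/3}(a-1-w)-\Theta a^{2/3}\big\}\ge-\tfrac12t^{1/3}(1+w)-C\Theta^3t^{-2/3}.
\]
The last term is $O(t^{1/3})$, and Theorem \ref{t1} is proved.\qed

\section{Proof of Theorem \ref{t2}}\label{s:two}

Let $n$ be the power of $2$ in $(\ell/2,\ell]$. Cover $\Lambda$ by at most $|\Lambda|/n+1$ consecutive blocks $I_j=(x_j,x_j+n]\cap\Z$. Put $\rho_j=u(t,x_j)$. The backward characteristic from $(t,x_j)$ is
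\[
\gamma_j(s)=x_j-v(\rho_j)(t-s)=\frac st\,x_j+\Big(1-\frac st\Big)y(x_j).
\]
Since $y$ is nondecreasing, $\gamma_{j+1}(s)-\gamma_j(s)\ge ns/t$. So the triangles
\[
\mathcal T_j=\{(s,z)\in[0,t]\times\Z:\ 0<z-\gamma_j(s)<ns/t\}
\]
are disjoint. We regard a ring at time $s$ on the bond $(z,z+1)$ as a marked point at $(s,z)$.

Let $\zeta^j$ be an ASEP which uses the original clocks in $\mathcal T_j$ and new clocks elsewhere, and which starts from a new Bernoulli configuration of density $\rho_j$. All the new randomness is independent of the rest, and independent for different $j$. Then the configurations $\zeta_t^j$ are \emph{independent}, and $\zeta^j_t$ is Bernoulli of density $\rho_j$. We prove two estimates.

\begin{lem}\label{l:A}
$\sum_j\E|\eta_t-\xi_t^{\rho_j}|_{I_j}\le C\delta(|\Lambda|+t)$.
\end{lem}

\begin{lem}\label{l:B}
For each $j$, $\E|\xi_t^{\rho_j}-\zeta_t^j|_{I_j}\le Ct^{1/3}$.
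\end{lem}

Together they show that $\mu_t$ is within $C\delta(|\Lambda|+t)$, for $\W_\Lambda$, of the product measure with density $\rho_j$ on $I_j$. By \eqref{lax}, the distance from that measure to $\nu_t$ is at most
\[
\sum_j\sum_{x\in I_j}|\bar u_t(x)-\rho_j|\le\frac n{2t}\sum_j\big(n+y(x_j+n)-y(x_j)\big)\le C\delta(|\Lambda|+t).
\]
This proves Theorem \ref{t2}. It remains to establish the lemmas.

\subsection{Proof of Lemma \ref{l:A}}

\step{Step 1: location of the exit point.} Let $x\in\Z$ and $K\ge1$. We show that, with probability at least $1-C_mK^{-m}$, the height $h_0$ exits at $x$
\begin{equation}\label{exit}
\text{left of }\lceil y(x+K\ell)+2K\ell\rceil\quad\text{and right of }\lfloor y(x-K\ell)-2K\ell\rfloor.
\end{equation}
We prove the first assertion for any minimizer $y_*$ of $F_{x+K\ell}$. The second then follows by the symmetry, which turns $u_0$ into $1-u_0(-\,\cdot)$ and preserves Hypothesis \ref{h1}.

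Suppose first that $y_*+K\ell\ge x+t$, and let $y=\lceil y_*+2K\ell\rceil$. The symmetric form of Lemma \ref{l:loc}(i) gives $\Phi h_0^{\le y}(x)=h_t(x)\le\Phi h_0^{\ge y}(x)$ with probability at least $1-Ce^{-cK}$.

Otherwise $y_*\in[x-t,x+t]$, and Proposition \ref{p:hl} applies with $z_0=\lceil y_*+K\ell\rceil$. Call $\Theta'\ge0$ the error term in \eqref{upper}. For $z\ge z_0$, put $a=(z-y_*)/\ell\ge1$. By \eqref{growth}, $F_x(z)-F_x(y_*)\ge\frac12Kt^{1/3}a$. Therefore
\[
\Phi h_0^{\ge z_0}(x)-\Phi h_0^{\le z_0}(x)\ge\inf_{a\ge1}\big(\tfrac12Kt^{1/3}-2\Theta-\Theta'\big)a.
\]
By Markov's inequality, this is nonnegative with probability at least $1-C_mK^{-m}$. In that case $h_0$ exits left of $z_0$, hence of any larger integer.

\step{Step 2: summation over the blocks.} Use \eqref{exit} at $x_j+n$ and at $x_j$. By \eqref{lax}, Lemma \ref{l:comp} applies on $I_j$ with $\rho=\rho_j$, $y_0=y(x_j)$ and
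\[
d_{K,j}=y(x_j+2K\ell)-y(x_j-2K\ell)+2K\ell.
\]
Near a shock, $d_{K,j}$ may be of order $t$. However, \eqref{sum} gives $\sum_jd_{K,j}\le CK^2(|\Lambda|+t)$. Multiplying by $\delta K^{-4}$ and summing over $K$ proves the lemma.\qed

\subsection{Changing the clocks away from a characteristic}
The proof of Lemma \ref{l:B} needs a space-time version of Lemma \ref{l:loc}(ii). Related couplings in a moving frame are used for periodic ASEP by \citet{ACS26}.

\begin{prop}\label{p:noise}
Let $s\ge1$, $r\ge0$, $\rho\in[0,1]$, $v=v(\rho)$ and $a<a'$. Let $A\subset[0,s]\times\Z$ be a deterministic Borel set which does not meet the strip $\{(s',z):a<z-vs'<a'\}$. Start two processes from the same Bernoulli configuration of density $\rho$. For the second one, replace the clocks in $A$ by independent copies. With probability at least $1-C\exp(-cr/s^{2/3})$, the two agree at time $s$ at all sites $z$ with $a+r<z-vs<a'-r$.
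\end{prop}

\begin{proof}
We can replace the clocks on one side of the strip and then on the other. By the symmetry, it is thus enough to consider $A\subset\{z-vs'\le a\}$. Let $P(s,r)$ be the supremum, over $a$ and such sets $A$, of the probability of a disagreement at time $s$ at some site $z>a+vs+r$.

If $s<2$, any bond to the right of $a+2$ without a ring stops the disagreements. Hence $P(s,r)\le Ce^{-cr}$. If $s\ge2$, we claim that
\begin{equation}\label{rec}
P(s,r+r')\le2P(s/2,r)+C\exp\big(-cr'/(s/2)^{2/3}\big).
\end{equation}
Introduce an intermediate process, for which the clocks in $A$ are replaced only up to time $s/2$. It coincides with the second process at time $s/2$, when both are in equilibrium. So the comparison between these two costs $P(s/2,r)$.

Now compare it with the first process. Outside an event of probability $P(s/2,r)$, they agree at time $s/2$ on $(y,\infty)$, where $y=\lfloor a+vs/2+r\rfloor$. Their heights $h$ at that time then have the same $h^{\ge y}$, up to a constant. Afterwards they use the same clocks. Each of the two is in equilibrium at time $s/2$, and independent of the later clocks. So Lemma \ref{l:loc}(ii) applies to each of them separately, with $J=[y,\infty)$ and $x=\lfloor a+vs+r+r'\rfloor$. Each agrees on $(x,\infty)$ with the evolution of its $h^{\ge y}$, except with a probability bounded by the last term of \eqref{rec}. This proves \eqref{rec}.

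Let $2^M\le s<2^{M+1}$ and $r_k=2^{-k/3}r/5$, so that $\sum_{k\ge1}r_k\le r$. Iterate \eqref{rec} with $r'=r_1,\dots,r_M$, and use $r_{M+1}$ for the last time interval. We get
\[
P(s,r)\le C\sum_{k=1}^{M+1}2^k\exp\big(-c\,2^{k/3}r/s^{2/3}\big).
\]
This gives the result for $r\ge s^{2/3}$. For smaller $r$ there is nothing to prove.
\end{proof}

\subsection{Proof of Lemma \ref{l:B}}
We drop the index $j$, and write $\xi=\xi^{\rho_j}$ and $I=(x,x+n]\cap\Z$. Near the ends of $I$, the processes $\xi$ and $\zeta$ share the relevant clocks only for a short time. So we work at all dyadic scales.

For $1\le2^k\le n$, let $s_k=2^{3k/2}\le t$. Let $\xi^{(k)}$ be the process which starts from $\xi_{t-s_k}$ at time $t-s_k$ and then uses the clocks of $\zeta$. For a dyadic interval $J=(x+i2^k,x+(i+1)2^k]\cap\Z\subset I$, set
\[
e(J)=\min(i,\,n2^{-k}-1-i),\qquad N_J=|\xi_t^{(k)}-\zeta_t|_J.
\]
Call $J$ \emph{good} if $\xi_t=\xi^{(k)}_t$ on $J$, and \emph{bad} otherwise.

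\step{Step 1: two estimates at scale $2^k$.} On $[t-s_k,t]$, the processes $\xi^{(k)}$ and $\zeta$ are in equilibrium with the same density and the same clocks. Since $|J|=s_k^{2/3}$, \eqref{force} gives
\begin{equation}\label{NJ}
\|N_J\|_{L^2}\le C\,2^{k/2}.
\end{equation}
Next, $ns_k/t\le\delta2^{3k/2}\le2^k$. So during $[t-s_k,t]$, the triangle $\mathcal T$ contains the strip $0<z-\gamma(s)<n-2^k$. If $e(J)\ge2$, we apply Proposition \ref{p:noise} with $r=(e(J)-2)2^k$. In all cases we obtain
\begin{equation}\label{bad}
\P(J\text{ is bad})\le Ce^{-c\,e(J)}.
\end{equation}

\step{Step 2: summation over the scales.} On a good $J$ we have $|\xi_t-\zeta_t|_J=N_J$. Each site of $I$ either lies in a maximal good dyadic interval or is a bad singleton. A maximal good interval is either $I$ or has a bad dyadic parent $\hat J$. Hence
\[
|\xi_t-\zeta_t|_I\le N_I+\sum_{J\ne I}N_J\1_{\hat J\text{ bad}}+\sum_{|J|=1}\1_{J\text{ bad}}.
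\]
At each scale, $e(\cdot)$ takes each value at most twice. By \eqref{NJ}, \eqref{bad} and the Cauchy--Schwarz inequality,
\[
\E|\xi_t-\zeta_t|_I\le C\sum_{1\le2^k\le n}2^{k/2}\sum_{i\ge0}e^{-ci/2}\le C\sqrt n\le Ct^{1/3}.
\]
This completes the proof of Lemma \ref{l:B} and of Theorem \ref{t2}.\qed

\section{Proof of Theorems \ref{t3} and \ref{t4}}\label{s:three}

\subsection{Lower bound for $\W_\Lambda(\mu_t,\nu_t)$}
We show that, on windows of length a large multiple of $\ell$, the number of particles does not fluctuate as it does under $\nu_t$. In this subsection, $C$ may also depend on $a$, $b$ and $T$.

\step{Step 1: reduction to independent variables.} Fix $K\ge1$ and let $L=\lceil K\ell\rceil$. For each integer $x$ with $(x,x+L]\cap\Z\subset\Lambda$, set
\[
\varphi_x(\eta)=\Big|\sum_{x<z\le x+L}\big(\eta(z)-\bar u_t(z)\big)\Big|,\qquad
\alpha_x=\frac{\E|B(y(x+L))-B(y(x))|}{\sqrt L},\qquad
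\beta_x=\frac{\nu_t(\varphi_x)}{\sqrt L}.
\]
We have $\sum_x|\varphi_x(\eta)-\varphi_x(\zeta)|\le L|\eta-\zeta|_\Lambda$. Moreover
\[
\varphi_x(\eta_t)=\big|B(y(x))-B(y(x+L))+R(x)-R(x+L)\big|.
\]
So Theorem \ref{t1} gives, with $C$ independent of $K$,
\begin{equation}\label{low}
\W_\Lambda(\mu_t,\nu_t)\ge\frac1{\sqrt L}\sum_x|\alpha_x-\beta_x|-\frac{CN^{4/3}}L.
\end{equation}

\step{Step 2: limits of $\alpha_x$ and $\beta_x$.} Write $y(x)=NY(x/N)$, where $Y(X)=X-Tv(\varrho(X))$ does not depend on $N$. Take $x=\lfloor NX\rfloor$, where $X\in(a,b)$ is a point of differentiability of $Y$. By the central limit theorem and uniform integrability,
\[
\beta_x\to\sqrt{2\chi(\varrho(X))/\pi}.
\]
In case (i), $B$ is bounded and $\alpha_x\to0$. In case (ii), we claim that for a.e.\ $X$,
\begin{equation}\label{alpha}
\alpha_x\to\sqrt{2\chi(\varrho(X))\,Y'(X)/\pi}.
\end{equation}
Indeed, $y(x)-NY(X)$ stays bounded, and $y(x+L)-y(x)=LY'(X)+o(L)$. If $Y'(X)=0$, the increment of $B$ has variance $o(L)$, and \eqref{alpha} holds. Since $Y$ is monotone, the image of $Y'(X)\,dX$ under $Y$ is dominated by Lebesgue measure. So for a.e.\ $X$ with $Y'(X)>0$, the point $Y(X)$ is a Lebesgue point of $\rho_0$. The first order condition in the Hopf--Lax formula then gives $\rho_0(Y(X))=\varrho(X)$. Thus the increment of $B$ is a sum of independent centred Bernoulli variables, of total variance $L\chi(\varrho(X))Y'(X)+o(L)$. This proves \eqref{alpha}.

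\step{Conclusion.} We have $Y'=1+2T\varrho'$, and $\varrho'(X)\ne0$ implies $0<\varrho(X)<1$. So in both cases the limits of $\alpha_x$ and $\beta_x$ differ on a set of positive measure. They do not depend on $K$. By Fatou's lemma, $\liminf N^{-1}\sum_x|\alpha_x-\beta_x|\ge\kappa$, for some $\kappa>0$ independent of $K$. Then \eqref{low} yields
\[
\liminf_{N\to\infty}N^{-2/3}\,\W_\Lambda(\mu_t,\nu_t)\ge\frac{\kappa}{T^{1/3}\sqrt K}-\frac CK,
\]
which is positive for large $K$. Theorem \ref{t3} is proved.\qed

\subsection{Lower bound for the mean density}
We use many small shocks, each of which is smeared by the initial fluctuations. Let $K\ge1$ be fixed below. Set $\theta=K\delta$ and $P=2\lceil5K\ell\rceil$, and take $t$ so large that $\theta\le1/8$. On $[-t,t]$, let $u_0$ be $2P$-periodic, equal to $\frac12-\theta$ on $(-P,0]$ and to $\frac12+\theta$ on $(0,P]$. Elsewhere let $u_0=\frac12$. The total variation of $u_0$ is at most $4\theta t/P+4\theta\le1$. Every minimizer of $F_x$ lies within $2\theta t=2K\ell$ of $x$.

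For $|z|\le P$, we have $F_0(z)=F_0(0)-\theta|z|+z^2/(4t)$. So $F_0$ has the two minimizers $\pm2K\ell$. Apply \eqref{upper} to both. Since $B$ is centred,
\[
\E h_t(0)-H_t(0)\le-\tfrac12\E|B(2K\ell)-B(-2K\ell)|+Ct^{1/3}\le(C-c\sqrt K)\,t^{1/3}.
\]
For $|x-P/2|\le\ell$, we have $y(x)=x+2K\ell$. So Theorem \ref{t1} gives $|\E h_t(P/2)-H_t(P/2)|\le Ct^{1/3}$. None of these constants depends on $K$. Fixing $K$ large and subtracting, we get
\[
\sum_{0<x\le P/2}|\E\eta_t(x)-\bar u_t(x)|\ge t^{1/3}.
\]
The same argument applies in each period contained in $[-t/2,t/2]$. For large $t$, there are at least $t/(4P)\ge ct^{1/3}$ such periods. Theorem \ref{t4} follows.\qed

\end{document}
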